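\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\nrm}[1]{\left\| #1 \right\|}
\newcommand{\tri}[1]{|\!|\!| #1 |\!|\!|}
\newcommand{\jump}[1]{[\![ #1 ]\!]}
\newcommand{\lip}[2]{\langle #1 , #2 \rangle_N}
\newcommand{\inn}{^{\rm in}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\osc}{\operatorname{osc}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
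\numberwithin{equation}{section}

\begin{document}
\title{Convergence Analysis for the Kawasaki Dynamics of the Periodic Ising--Kac Model:
the Mullins--Sekerka Flow and Its Fluctuations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive the Mullins--Sekerka flow, and the Gaussian fluctuations around it, from a conservative stochastic particle system. The system is the Kawasaki dynamics of the Ising model with a Kac potential, which may be anisotropic, at any temperature below the mean-field critical one. The lattice spacing $1/N$ and the interaction range $\eps$ tend to zero together, under an algebraic constraint $\eps\ge N^{-a}$. For well-prepared data, in every dimension $d\ge2$, the phase boundary follows the Mullins--Sekerka flow to within $O(\eps)$ for as long as that flow is smooth. For $d=2,3$ and $\eps$ a small negative power of $N$, the fluctuation field has size $(\eps N^d)^{-1/2}$, concentrates on the moving interface, and converges to the solution of a linearized stochastic Mullins--Sekerka equation. Following Strang's technique, we compare the process with a constructed profile of very high consistency order. A linear stability estimate that is uniform in $\eps$ replaces the Gronwall step of the relative entropy method. The a-priori bound that this requires is imposed by killing the process and is recovered afterwards.
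\end{abstract}

\section{Introduction}

The goal of this paper is a microscopic derivation of the Mullins--Sekerka flow
\begin{equation}\label{MS}
\Delta\mu=0\ \text{ in }\Omega^\pm_t,\qquad
2m_*\mu=-D^2\tau(n):\nabla n,\quad
2m_*V=-\sigma_*\jump{\partial_n\mu}\ \text{ on }\Gamma_t,
\end{equation}
and of its thermal fluctuations. Here $\Gamma_t$ is a closed hypersurface that divides the torus $\T^d=\mathbb R^d/\mathbb Z^d$, $d\ge2$, into two phases $\Omega_t^\pm$. The unit normal $n$ points into $\Omega^+_t$, $V$ is the normal velocity, and $\jump f=f^+-f^-$. The constants $m_*,\sigma_*$ and the surface tension $\tau$ are determined by the following model.

Each site $x$ of the lattice $\T_N=(N^{-1}\mathbb Z/\mathbb Z)^d$ carries a spin $s_x=\pm1$. The energy is
\begin{equation}\label{Ham}
H(s)=-\frac1{2N^d}\sum_{x,y}J_\eps(x-y)s_xs_y,\qquad J_\eps=\eps^{-d}J(\cdot/\eps).
\end{equation}
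Neighboring spins are exchanged at rates in detailed balance with $\exp(-\beta H)$, so the total magnetization is conserved. We assume the following.
\begin{description}
\item A1. $J$ is smooth, non-negative and supported in the unit ball, with $J(0)>0$ and $\int J=1$.
\item A2. $J$ is even. It need not be radial.
\item A3. $\beta>1$.
\end{description}
Put $g(m)=\beta^{-1}\operatorname{artanh}m$ and $\sigma(m)=\beta(1-m^2)$. Let $m_*$ be the positive root of $g(m)=m$, and let $\sigma_*=\sigma(m_*)$. Note that $g'(m_*)>1$.

For fixed $\eps$ and $N\to\infty$, the magnetization solves the nonlocal Cahn--Hilliard equation
\begin{equation}\label{nCH}
\partial_tm=\nabla\cdot\Big(\sigma(m)\nabla\frac{g(m)-J_\eps*m}{\eps}\Big)
=\frac1\eps\Big(\Delta m-\nabla\cdot\big(\sigma(m)\nabla J_\eps*m\big)\Big);
\end{equation}
see \cite{LOP,GL1}. Giacomin and Lebowitz \cite{GL2} predicted from formal expansions of \eqref{nCH} that the phase boundaries of the spin system move by \eqref{MS}. For the general problem of interface motion in stochastic models, see \cite{Sp}. A Langevin equation for such an interface was proposed by Kawasaki and Ohta \cite{KO}.

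Rigorous derivations of curvature driven motion are available for dynamics that do not conserve the magnetization. These include the Glauber dynamics with Kac potentials \cite{DOPT,KS} and Glauber--Kawasaki dynamics \cite{FT,Fu}. They use a comparison principle, which \eqref{MS} and \eqref{nCH} lack. For the local Cahn--Hilliard equation, the limit \eqref{MS} was found in \cite{Pe} and proved in \cite{ABC}, with the spectral estimate of \cite{Ch}; a different expansion is given in \cite{CCO}. Spectral estimates for the nonlocal operator were obtained in one dimension in \cite{OL} and in two dimensions in \cite{Or}. As for fluctuations, \cite{BBB} treats a front of the one-dimensional stochastic Cahn--Hilliard equation, and \cite{Wu,Zh} treat one-dimensional Kac--Kawasaki models near criticality. To our knowledge, neither \eqref{MS} nor its fluctuations have been obtained from a particle system in a joint scaling limit.

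Here we obtain both, with $\eps$ a power of $N$. This does not follow by combining \cite{GL1} with a sharp interface limit for \eqref{nCH}. That would give an iterated limit and say nothing about fluctuations. Moreover, the usual hydrodynamic error bounds grow exponentially in a power of $1/\eps$, which restricts $1/\eps$ to a power of $\log N$.

We regard the spin system as a random discretization of \eqref{nCH}, and adopt the plan that Guan, Lowengrub and Wang \cite{GLW}, following Strang \cite{St}, used for a difference scheme. The comparison is made with a constructed solution of higher consistency order. The error is estimated under an a-priori assumption. The surplus accuracy then pays for inverse inequalities and restores the assumption. Our deterministic ingredients follow the strategy of \cite{ABC,CCO,Ch,Or}; we prove them in the form needed here. The entropy inequality is Yau's \cite{Ya}, and the integration by parts along a flow is due to Jara and Menezes \cite{JM}. The main new step is the coupling of the entropy estimate with linear stability, in a way that loses only powers of $\eps$.

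The paper is organized as follows. Section~\ref{sec-prelim} collects facts on the planar front. Section~\ref{sec-model} defines the dynamics and the limit objects, and states the results. Section~\ref{sec-cons} contains the higher order consistency analysis, and Section~\ref{sec-lin} the linear stability analysis. The two theorems are proved in Section~\ref{sec-conv}.

\section{The planar front and useful identities}\label{sec-prelim}

We write $(\cdot,\cdot)$ and $\nrm\cdot$ for the $L^2$ product and norm, and $\nrm\cdot_{-1}$ for the norm dual to $H^1(\T^d)$. Constants $C,c>0$ are independent of $N$ and $\eps$, and $\eps$ is always small. The notation
\[
X\preceq Y\quad\text{means}\quad |X|\le C\eps^{-l}Y\ \text{ with an exponent $l$ that depends only on $d$.}
\]
For a lattice function $u$ and $x\in\T^d$, set
\[
\lip u\phi=N^{-d}\sum_yu_y\phi(y),\qquad (J_\eps\star u)(x)=\lip u{J_\eps(x-\cdot)}.
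\]
A function of $z\in\mathbb R$ and other variables is \emph{rapidly decreasing} if all its derivatives are $O(|z|^{-l})$ for every $l$, locally uniformly in the other variables.

We use the classical ground state identity, which follows by expanding the square. If $Lu=Gu-j*u$, with a function $G$ and an even kernel $j$, and if $\Psi>0$, then
\begin{equation}\label{gs}
(L(\Psi v),\Psi v)=\frac12\iint j(x-y)\Psi(x)\Psi(y)|v(x)-v(y)|^2+\int\Psi\,(L\Psi)\,v^2 .
\end{equation}

For $p\in\mathbb R^d\setminus\{0\}$, let $j_p$ be the density of $p\cdot y$ under $J(y)dy$. It is smooth, even and compactly supported, and $j_p(0)>0$. The following fact is cited from \cite{BFRW}; see also \cite[Ch.~8]{Pr}. The problem
\begin{equation}\label{front}
g(q)=j_p*q,\qquad q(\pm\infty)=\pm m_*,\qquad q(0)=0
\end{equation}
has exactly one non-decreasing solution $q=q(z,p)$. It is smooth and odd in $z$, and $q'=\partial_zq>0$. Put $\cL u=g'(q)u-j_p*u$, so that $\cL q'=0$.

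\begin{lem}\label{lem-front}
The function $q$ is smooth in $(z,p)$, and $q'$ is rapidly decreasing. If $f$ is rapidly decreasing and $\int fq'=0$, then $\cL u=f$ has a unique rapidly decreasing solution with $\int uq'=0$. It depends smoothly on $p$ and on any parameters in $f$.
\end{lem}

\begin{proof}
Since $g'(m_*)>1$, a bounded solution of $\cL u=f$ satisfies
\[
|u(z)|\le|f(z)|+(1-c)\sup_{|z'-z|\le|p|}|u(z')|\qquad\text{for large }|z|.
\]
Iterate this about $|z|/(2|p|)$ times, and differentiate $u=(f+j_p*u)/g'(q)$. We find that $u$ is rapidly decreasing in $z$ if $f$ is. This applies to $q'$. It also applies to $L^2$ solutions, which are bounded by the last formula.

On $L^2$, the operator $g'(q)^{-1}\cL$ is a compact perturbation of the invertible operator $I-g'(m_*)^{-1}j_p*$. So $\cL$ is self-adjoint and Fredholm. By \eqref{gs} with $\Psi=q'$, its kernel is spanned by $q'$. As $q'$ is even, $\cL$ is invertible on odd $H^1$ functions. The implicit function theorem thus gives solutions $\tilde q$ of \eqref{front} that are smooth in $p$ near any given $p_0$. For $p$ near $p_0$, $\tilde q'$ is positive on an interval outside which $g'(\tilde q)>1$. It tends to zero at infinity, and $g'(\tilde q)\tilde q'=j_p*\tilde q'$ excludes a negative minimum. Hence $\tilde q=q$.

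Finally, $\cL+q'\otimes q'$ is invertible on $L^2$ and smooth in $p$. By induction, the derivatives of $q$ and $u$ in the parameters solve equations $\cL v=\tilde f$ with rapidly decreasing right sides.
\end{proof}

Let $F_0'(m)=g(m)-m$ and $F_0(\pm m_*)=0$, and write $z^+=z+p\cdot y$. The surface tension in \eqref{MS} is the one-homogeneous function
\[
\tau(p)=\int F_0(q)\,dz+\frac14\iint J(y)\big(q(z^+)-q(z)\big)^2dy\,dz .
\]

\begin{lem}\label{lem-tau}
With $q_\xi=\xi\cdot\partial_pq$, we have
\begin{equation}\label{D2tau}
D^2\tau(p)\xi\cdot\xi=\iint J(y)\,q'(z)\Big(\tfrac12(\xi\cdot y)^2q'(z^+)+(\xi\cdot y)\,q_\xi(z^+)\Big)dy\,dz .
\end{equation}
This is positive if $\xi\ne0$ and $\xi\cdot p=0$.
\end{lem}

\begin{proof}
By \eqref{front}, the variation of $q$ does not contribute to $D\tau$. An integration by parts gives $D\tau\cdot\xi=\frac12\iint J(y)(\xi\cdot y)q'(z)q(z^+)$. Differentiate again. The term containing $q_\xi'(z)q(z^+)$ equals the one containing $q'(z)q_\xi(z^+)$, by an integration by parts and the substitution $(z,y)\mapsto(z^+,-y)$. This proves \eqref{D2tau}.

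The measure $dM=J(y)q'(z)q'(z^+)\,dy\,dz$ is invariant under that substitution. Put $v=q_\xi/q'$ and $Dv=v(z^+)-v(z)$. Then \eqref{D2tau} equals $\frac12\int(\xi\cdot y)(\xi\cdot y+Dv)\,dM$. Differentiation of \eqref{front} gives $\cL q_\xi=\int J(y)(\xi\cdot y)q'(z^+)\,dy$. Testing this with $q_\xi$ and using \eqref{gs}, we get $\int Dv\,(\xi\cdot y+Dv)\,dM=0$. So \eqref{D2tau} equals $\frac12\int(\xi\cdot y+Dv)^2dM$. It is positive because $Dv$ depends on $y$ only through $p\cdot y$.
\end{proof}

\section{The Kawasaki dynamics and its limits}\label{sec-model}

\subsection{The spin exchange dynamics}

A bond is a pair $b=(x,x')$ with $x'=x+{\bf e}_i/N$. Let $s^b$ be the configuration $s$ with the two spins of $b$ exchanged. The Kawasaki dynamics is the Markov chain with generator
\begin{equation}\label{gen}
\cG f(s)=\frac{N^2}{\eps}\sum_bc_b(s)\big(f(s^b)-f(s)\big),\qquad c_b(s)=\Phi\big(\beta(H(s^b)-H(s))\big).
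\end{equation}
The function $\Phi$ is smooth and positive, with $\Phi(0)=1$ and $\Phi(E)=\exp(-E)\Phi(-E)$. In particular $\Phi'(0)=-\frac12$. An example is the heat bath rate $2/(1+\exp E)$. The local magnetization is $h_t=J_\eps\star s(t)$.

\subsection{The linearized and the stochastic Mullins--Sekerka equations}\label{subsec-MS}

Fix a smooth embedded solution $\Gamma=(\Gamma_t)_{0\le t\le T}$ of \eqref{MS}. Neither $\Gamma_t$ nor the phases need be connected. Let $\partial_t^\circ$ be the normal time derivative and $\kappa=\operatorname{div}_\Gamma n$. Under a normal displacement $\gamma$, the first variation of $-D^2\tau(n):\nabla n=-\operatorname{div}_\Gamma D\tau(n)$ is the self-adjoint Jacobi operator
\[
\mathsf S\gamma=\operatorname{div}_\Gamma\big(D^2\tau(n)\nabla_\Gamma\gamma\big)+\big(D^2\tau(n):(\nabla n)^2\big)\gamma .
\]
The variation $\dot\mu$ of $\mu$ is harmonic in $\Omega_t^\pm$, with boundary values $(2m_*)^{-1}\mathsf S\gamma-\gamma\,\partial_n\mu^\pm$. Since $\jump{\partial_n^2\mu}=-\kappa\jump{\partial_n\mu}$, the first variation of $2m_*V+\sigma_*\jump{\partial_n\mu}$ is
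\[
\cM\gamma=2m_*(\partial_t^\circ\gamma+\kappa V\gamma)+\sigma_*\jump{\partial_n\dot\mu}.
\]
We identify a function $\varphi$ on $\Gamma_t$ with its harmonic extension to both phases. Green's formula gives the adjoint
\begin{equation}\label{Mstar}
\cM^*\varphi=-2m_*\partial_t^\circ\varphi-\mathsf S\Lambda-\sigma_*\jump{\partial_n\mu\,\partial_n\varphi},
\qquad\Lambda:=-\frac{\sigma_*}{2m_*}\jump{\partial_n\varphi}.
\end{equation}

Dirichlet-to-Neumann maps are pseudodifferential operators with principal symbol $|\xi|$. So $\cM-2m_*\partial_t^\circ$ has order three and principal symbol $\sigma_*m_*^{-1}|\xi|\,D^2\tau(n)\xi\cdot\xi$, which is positive by Lemma~\ref{lem-tau}. G\aa rding's inequality and the energy method \cite[Ch.~7]{Ta} therefore apply. For smooth $f$, each of the problems
\begin{equation}\label{solv}
\cM\gamma=f,\quad\gamma(0)=0;\qquad\qquad\cM^*\varphi=f,\quad\varphi(T)=0
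\end{equation}
has a unique smooth solution on $[0,T]$.

Let $\Xi$ be the centered Gaussian noise on $\Gamma$ with
\begin{equation}\label{noise}
\mathbb E\,\Xi(\varphi)^2=2(1-m_*^2)\int_0^T\!\!\int_{\T^d}|\nabla\varphi|^2\,dx\,dt .
\end{equation}
The linearized stochastic Mullins--Sekerka equation is
\begin{equation}\label{SMS}
\cM\gamma=\Xi,\qquad\gamma(0)=0 .
\end{equation}
Its solution is the random distribution given by
\begin{equation}\label{dual}
2m_*\int_0^T\!\!\int_{\Gamma_t}\gamma\psi=\Xi(\varphi),\qquad\text{where }\ \cM^*\varphi=2m_*\psi|_\Gamma,\quad\varphi(T)=0 .
\end{equation}

\subsection{Convergence results}

For each integer $K\ge1$ we construct in Section~\ref{sec-cons} a deterministic profile $m_A(x,t)$. It depends on $K$, $\eps$ and $\Gamma$, but not on $N$. It is a corrected version of the front $q$, placed along $\Gamma_t$, and it solves \eqref{nCH} up to $O(\eps^K)$. Let $\nu_t$ be the product measure under which $s_x$ has mean $m_A(x,t)$. We start the process \eqref{gen} from $\nu_0$, and put
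\[
\omega_x(t)=s_x(t)-m_A(x,t).
\]

\begin{thm}\label{thm-LLN}
Let $d\ge2$. There are $a_d>0$ and $K_d$, depending only on $d$, with the following property. Assume A1--A3, let $K\ge K_d$, and let $\eps=\eps_N\to0$ with $\eps\ge N^{-a_d}$. Then for large $N$, with probability at least $1-C(N^{-1}+\eps^{K/2})$,
\begin{equation}\label{LLN1}
|h_t(x)\mp m_*|\le C\eps+C\Big(1+\frac{\operatorname{dist}(x,\Gamma_t)}\eps\Big)^{-2}
\qquad\text{for all }t\in[0,T],\ x\in\Omega^\pm_t .
\end{equation}
On the same event, uniformly at any fixed positive distance from $\Gamma$,
\begin{equation}\label{LLN2}
h_t=\pm m_*+\frac{\eps\mu}{g'(m_*)-1}+O(\eps^2).
\end{equation}
\end{thm}

\begin{thm}\label{thm-CLT}
Let $d=2$ or $3$. The constant $a_d$ can be chosen so that the following also holds. In the setting of Theorem~\ref{thm-LLN}, suppose that $\eps^K\le N^{-2}$. Then
\[
(\eps N^d)^{1/2}\int_0^T\lip{\omega(t)}{\psi(t)}\,dt\ \longrightarrow\ -2m_*\int_0^T\!\!\int_{\Gamma_t}\gamma\psi
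\]
in law, jointly for any finite set of $\psi\in C_c^\infty(\T^d\times(0,T))$. Here $\gamma$ solves \eqref{SMS}.
\end{thm}

\begin{rem}
Both theorems apply to $\eps=N^{-a}$ for every $0<a\le a_d$, once $K\ge\max(K_d,2/a)$. The limit in Theorem~\ref{thm-CLT} is the change of magnetization caused by displacing the interface by $(\eps N^d)^{-1/2}\gamma$. As in \cite{ABC}, the data are well prepared and the limit flow is smooth. We do not optimize $a_d$, and we make no claim for interactions whose range in lattice units is bounded.
\end{rem}

\section{Higher order consistency analysis: asymptotic expansion of the magnetization}\label{sec-cons}

\subsection{Two-scale expansions}

In this subsection and the next, $\Gamma$ is any smooth evolving hypersurface near the given one. It need not solve \eqref{MS}, and it may depend smoothly on finitely many parameters. The symbol $\partial$ denotes a derivative in $x$, $t$ or a parameter.

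Fix a small $r_0$. Let $\varrho$ be the signed distance to $\Gamma_t$, positive in $\Omega^+_t$, and smoothly truncated to non-zero constants beyond distance $3r_0$. Put $n=\nabla\varrho$. Let $\chi=\chi(\varrho)$ be a cutoff that equals $1$ for $|\varrho|\le r_0$ and $0$ for $|\varrho|\ge2r_0$. Unless they are extended harmonically, functions on $\Gamma_t$ are taken constant along normals. Let $\eta(z)$ be smooth and monotone, with $\eta=0$ for $z\le-1$ and $\eta=1$ for $z\ge1$. Given smooth functions $u^\pm$ on $\overline{\Omega^\pm}$, we extend them across $\Gamma$ by a fixed linear (Seeley) extension along normals, and set
\[
u^\sharp=\eta(z)u^++(1-\eta(z))u^- .
\]

A \emph{symbol} is a smooth function $u(x,t,z)$ with $\partial_zu$ rapidly decreasing. Write $[u]=u(x,t,\varrho/\eps)$. An $\eps$-dependent function $f$ belongs to the class $\cE$ if there are symbols $u_k$ with
\[
\Big|\partial^l\Big(f-\sum_{k<M}\eps^k[u_k]\Big)\Big|\le C_{M,l}\,\eps^{M-l}\qquad\text{for all }M,l .
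\]
Its \emph{inner limit} $f\inn$ is the restriction of $u_0$ to $x\in\Gamma_t$. Its \emph{outer coefficients} are $f_k^\pm=u_k(\cdot,\cdot,\pm\infty)$ on $\overline{\Omega^\pm}$. They are the coefficients of the ordinary expansion of $f$ away from $\Gamma$, and we use this notation for $f\in\eps^k\cE$ as well.

\begin{lem}\label{lem-E}
Let $f\in\cE$.
\begin{enumerate}
\item[(i)] $\cE$ is an algebra. It contains $G(f)$ if $G$ is smooth near the closure of the range of $u_0$. It contains $\eps\partial f$ and $J_\eps*f$, whose inner limits are $(\partial\varrho)\partial_zf\inn$ and $j_n*f\inn$. If a vector field $X$ in $(x,t)$ and the parameters has $X\varrho=0$, then $Xf\in\cE$ and $(Xf)\inn=Xf\inn$.
\item[(ii)] If $f\inn=0$ and $f_0^\pm=0$, then $f\in\eps\cE$.
\item[(iii)] If $f\inn$ does not depend on $z$, then $\partial f\in\cE$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from the chain rule and Taylor's formula. For the convolution, note that $J_\eps*[u]=[U]$ with
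\[
U=\int J(y)\,u\Big(x+\eps y,\,t,\,z+\int_0^1y\cdot\nabla\varrho(x+r\eps y,t)\,dr\Big)dy,
\]
and that $U$ is a symbol depending smoothly on $\eps\ge0$.

For (ii), write $u_0=\eta u^++(1-\eta)u^-+\tilde u$ with $u^\pm=u_0(\cdot,\cdot,\pm\infty)$. The function $u^+$ vanishes on $\Omega^+$, hence to infinite order on $\Gamma$. Also $[\eta u^+]$ is supported in $|\varrho|\le\eps$. So this term and its derivatives are $O(\eps^M)$ for all $M$, and the same holds for the second term. The symbol $\tilde u$ is rapidly decreasing and vanishes on $\Gamma$. Thus $\tilde u=\varrho v$ with $v$ rapidly decreasing, and $[\tilde u]=\eps[zv]$.

Part (iii) is (ii) applied to $\eps\partial f$.
\end{proof}

\subsection{Expansion around a prescribed interface}\label{subsec-exp}

We construct $m,\tilde\mu\in\cE$ and a defect $\lambda=\sum\eps^k\lambda_k$ on $\Gamma$ for which
\[
R=g(m)-J_\eps*m-\eps\tilde\mu,\qquad
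S=\partial_tm-\nabla\cdot(\sigma(m)\nabla\tilde\mu)-\eps^{-1}\chi\lambda[\eta']
\]
are small. The induction hypothesis is
\begin{equation}\label{Hk}
R\in\eps^{k+1}\cE,\qquad S\in\eps^{k-1}\cE,\qquad S^\pm_{k-1}=0 .
\end{equation}
By \eqref{front} and Lemma~\ref{lem-E}, it holds for $k=0$ with $\tilde\mu=0$, $\lambda=0$ and
\[
m=\big[\chi\,q(z,n)+(1-\chi)\,m_*(2\eta-1)\big].
\]
The passage from $k$ to $k+1$ has two steps.

\emph{Step (a).} Let $R_0=(\eps^{-k-1}R)\inn$ and $v_\Gamma=(2m_*)^{-1}\int R_0q'\,dz$. Solve
\[
\sigma_*\Delta v^\pm=S_k^\pm\ \text{ in }\Omega^\pm_t,\qquad v^\pm=v_\Gamma\ \text{ on }\Gamma_t,
\]
and put $u^\pm=(v^\pm-R^\pm_{k+1})/(g'(m_*)-1)$. On $\Gamma$, the function $v_\Gamma-R_0-\cL u^\sharp$ is rapidly decreasing and orthogonal to $q'$. By Lemma~\ref{lem-front} it equals $\cL\tilde u$ for a rapidly decreasing $\tilde u$. Add $\eps^{k+1}[u^\sharp+\chi\tilde u]$ to $m$ and $\eps^k[v^\sharp]$ to $\tilde\mu$.

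The inner and outer limits of $\eps^{-k-1}R$ now vanish, so $R\in\eps^{k+2}\cE$. By Lemma~\ref{lem-E}(iii), $\nabla[v^\sharp]\in\cE$, so $S$ stays in $\eps^{k-1}\cE$. Away from $\Gamma$, $S$ has changed by $-\eps^k\sigma_*\Delta v^\pm+O(\eps^{k+1})$. Hence now $S^\pm_{k-1}=S_k^\pm=0$.

\emph{Step (b).} The function $S_*=(\eps^{1-k}S)\inn$ is rapidly decreasing. Put
\[
\lambda_k=\int S_*\,dz,\qquad
\tilde v=\chi\int_0^z\frac1{\sigma(q(z'))}\int_{-\infty}^{z'}(S_*-\lambda_k\eta')\,dz''\,dz' .
\]
Then $\tilde v$ is a symbol. Add $\eps^{k+1}[\tilde v]$ to $\tilde\mu$ and $\eps^k\lambda_k$ to $\lambda$. This removes the inner limit $S_*$. It changes neither $S^\pm_{k-1}$ nor $S_k^\pm$, and it changes $R$ by an element of $\eps^{k+2}\cE$. By Lemma~\ref{lem-E}(ii), \eqref{Hk} holds for $k+1$.

We identify the terms with $k=0$. Taylor expansion of the convolution gives, with $B=\nabla n$,
\[
R_0=-\int J(y)\Big(\tfrac12(y\cdot By)\,q'(z^+)+By\cdot\partial_pq(z^+)\Big)dy .
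\]
Diagonalizing $B$ and using \eqref{D2tau}, we get $2m_*v_\Gamma=-D^2\tau(n):B$. So $v^\pm$ is the function $\mu$ defined by the first two equations of \eqref{MS}. In step (b) we have $S_*=-Vq'-\partial_z\big(\sigma(q)(\partial_n\tilde\mu)\inn\big)$. Therefore
\begin{equation}\label{lambda0}
\lambda_0=-2m_*V-\sigma_*\jump{\partial_n\mu}.
\end{equation}

\subsection{Correction of the interface}

We stop the induction when \eqref{Hk} holds with $k=K+2$. No free choices were made, so each $\lambda_k$ is a function of the evolving hypersurface. It depends smoothly on parameters whenever the hypersurface does.

Return to the solution $\Gamma$ of \eqref{MS}. Let $\lambda_k(\gamma)$ be the defect of the normal graph of $\gamma$ over $\Gamma$, pulled back to $\Gamma$. By \eqref{lambda0}, $\lambda_0(0)=0$, and the derivative of $\lambda_0$ at $0$ is $-\cM$. Suppose that $\gamma=\sum_{1\le i<k}\eps^i\gamma_i$ gives
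\[
\sum_{i\le K+1}\eps^i\lambda_i(\gamma)=\eps^kf_k+O(\eps^{k+1}),
\]
as it does for $k=1$. Adding $\eps^k\gamma_k$ to $\gamma$ changes the left side by $-\eps^k\cM\gamma_k+O(\eps^{k+1})$. We solve $\cM\gamma_k=f_k$ by \eqref{solv} and gain one order. After $K$ steps, $\lambda=O(\eps^{K+1})$.

Let $\Gamma^{\eps'}$ be the graph of $\sum_{i\le K}(\eps')^i\gamma_i$. Apply Section~\ref{subsec-exp} to this family, with $\eps'$ as a parameter, and then set $\eps'=\eps$. The resulting function $m$ is $m_A$. From now on $\varrho$, $n$ and $\chi$ refer to $\Gamma^\eps$. Define
\begin{gather*}
\mu_A=\eps^{-1}\big(g(m_A)-J_\eps*m_A\big)=\tilde\mu+\eps^{-1}R,\qquad\sigma_A=\sigma(m_A),\\
X_i=\chi(\partial_i-n_i\partial_n),\qquad\Upsilon=1+\eps^{-1}(1+|\varrho|/\eps)^{-2}.
\end{gather*}
We have $X_i\varrho=0$, and $\mu_A\inn$ does not depend on $z$. So \eqref{Hk} and Lemma~\ref{lem-E} give the following.

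\begin{prop}\label{prop-mA}
The profile $m_A$ satisfies $|m_A|\le m_*+C\eps$, $|\partial^lm_A|\le C_l\eps^{-l}$, and
\begin{gather}
|\partial_tm_A-\nabla\cdot(\sigma_A\nabla\mu_A)|\le C\eps^K,\label{resid}\\
|\nabla\mu_A|+|X_im_A|\le C,\qquad|\partial m_A|+|X_i\partial m_A|\le C\Upsilon.\label{bounds}
\end{gather}
Moreover $\eps\,\partial_nm_A=q'(\varrho/\eps,n)+O(\eps)$ for $|\varrho|\le r_0$.
\end{prop}

Put $Le=g'(m_A)e-J_\eps*e$. The linearization of \eqref{nCH} at $m_A$, and its adjoint, are
\begin{align}
\cA e&=\nabla\cdot\big(\eps^{-1}\sigma_A\nabla Le+\sigma'(m_A)\,e\,\nabla\mu_A\big),\nonumber\\
\cA^*\phi&=\eps^{-1}L\,\nabla\cdot(\sigma_A\nabla\phi)-\sigma'(m_A)\nabla\mu_A\cdot\nabla\phi\label{Astar1}\\
&=\eps^{-1}\big(\Delta\phi-2\beta m_A\nabla(J_\eps*m_A)\cdot\nabla\phi-J_\eps*\nabla\cdot(\sigma_A\nabla\phi)\big).\label{Astar2}
\end{align}

\subsection{Consistency with the lattice dynamics}

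Throughout, $a_d$ is small enough that any fixed power of $1/\eps$ depending only on $d$ is $o(N)$. The total truncation error will be measured by
\[
\varsigma=N^{-2}\log N+\eps^K .
\]
We call a function of $s$ a \emph{remainder of size $A$} if it is the sum of a function bounded by $A\varsigma$ and of
\begin{equation}\label{types}
N^{-d}\sum_{b}G_b\,\omega_x\omega_{x'},\qquad
N^{-2d}\sum_{x,y}G_{xy}\,\omega_x\omega_y,\qquad
N^{-2d}\sum_{b,y}G_{by}\,\omega_x\omega_{x'}\omega_y .
\end{equation}
Here $b=(x,x')$, and the coefficients are deterministic and bounded by $A$. Let $\cG^*$ be the adjoint of $\cG$ in $L^2(\nu_t)$.

\begin{prop}\label{prop-lattice}
For smooth $\phi(x,t)$,
\begin{equation}\label{dynkin}
(\partial_t+\cG)\lip\omega\phi=\lip\omega{\partial_t\phi+\cA^*\phi}+F^\phi,
\end{equation}
where $F^\phi$ is a remainder of size $\preceq\nrm{\phi(t)}_{C^4}$. Also, $F^0:=N^{-d}(\cG^*1-\partial_t\log\nu_t)$ is a remainder of size $\preceq1$.
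\end{prop}

\begin{proof}
We may assume $\nrm{\phi(t)}_{C^4}=1$. Write $\simeq$ for equality up to an error $\preceq N^{-2}$. Let $\nabla_bu=u(x')-u(x)$ and $D=s_{x'}-s_x$, so that $D^2=2(1-s_xs_{x'})$ and $D^3=4D$. Let $\Av=N^{-d}\sum_b$, with smooth factors evaluated at the midpoint of $b$, and let $i$ be the direction of $b$. The derivatives of $h=J_\eps\star s$ up to order four are $\preceq1$. We have
\[
H(s^b)-H(s)=D\nabla_bh-N^{-d}D^2\big(J_\eps(0)-J_\eps({\bf e}_i/N)\big).
\]
Since $J$ is even, the last term is $\preceq N^{-d-2}$ and can be dropped.

Now $\eps\cG\lip s\phi=-N^{2-d}\sum_bc_bD\nabla_b\phi$. Expand $c_b$ to second order. The term with $D^3=4D$ gains a factor $N^{-1}$ by summation by parts, and is then $\preceq N^{-2}$. Thus
\begin{equation}\label{expand}
\eps\cG\lip s\phi\simeq\lip s{\Delta\phi}+\beta\Av\big[(1-s_xs_{x'})\,\partial_ih\,\partial_i\phi\big].
\end{equation}
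Riemann sums and centered averages are second order accurate. Hence $h\simeq J_\eps*m_A+J_\eps\star\omega$ in $C^2$. Also, for a vector field $Y$ with $\nrm Y_{C^2}\preceq1$,
\begin{equation}\label{split}
\Av[(1-s_xs_{x'})Y_i]\simeq\sum_i\Big(\int(1-m_A^2)Y_i-\lip\omega{2m_AY_i}\Big)-\Av[\omega_x\omega_{x'}Y_i].
\end{equation}
Insert these in \eqref{expand}. By \eqref{resid}, the terms free of $\omega$ give $\eps\lip{\partial_tm_A}\phi$, up to an error $\preceq\varsigma$. By \eqref{Astar2}, the linear terms give $\eps\lip\omega{\cA^*\phi}$. The other terms have the form \eqref{types}. This proves \eqref{dynkin}.

For the second claim, put $U=\beta(g(m_A)-h)$. Since $\nu_t(s)$ is proportional to $\exp(\beta\sum_xg(m_A(x))s_x)$, detailed balance gives
\[
\eps N^{-d}\cG^*1=N^{2-d}\sum_b\Big(c_b(s^b)\frac{\nu_t(s^b)}{\nu_t(s)}-c_b(s)\Big)
\simeq N^{2-d}\sum_bc_b\big(\exp(-D\nabla_bU)-1\big).
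\]
Expand as before, and use $\nabla U+\beta\nabla h=\nabla m_A/(1-m_A^2)$ and \eqref{split}. The right side is
\begin{align*}
&\simeq\lip s{\Delta U}+\Av\Big[(1-s_xs_{x'})\frac{\partial_iU\,\partial_im_A}{1-m_A^2}\Big]\\
&\simeq\Big\langle\omega,\frac{\nabla\cdot((1-m_A^2)\nabla U)}{1-m_A^2}\Big\rangle_N-\Av\Big[\omega_x\omega_{x'}\frac{\partial_iU\,\partial_im_A}{1-m_A^2}\Big].
\end{align*}
Here $U\simeq\beta\eps\mu_A-\beta J_\eps\star\omega$. By \eqref{resid}, the part linear in $\omega$ cancels $\eps N^{-d}\partial_t\log\nu_t=\eps\lip\omega{\partial_tm_A/(1-m_A^2)}$ up to $O(\eps^K)$. The rest has the form \eqref{types}.
\end{proof}

\section{Stability analysis for the linearized equation}\label{sec-lin}

\subsection{Preliminary estimates at a fixed time}

In this subsection $t$ is fixed and $\Gamma$ stands for $\Gamma^\eps_t$. We first construct a positive approximate null vector of $L$. The use of the normal derivative for this purpose is modeled on \cite{SZ}. Since $L\nabla m_A=\eps\nabla\mu_A$,
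\[
L(n\cdot\nabla m_A)(x)=\eps\,n\cdot\nabla\mu_A+\int J_\eps(x-y)\big(n(x)-n(y)\big)\cdot\nabla m_A(y)\,dy .
\]
For $|\varrho(y)|\le r_0$ we have $\nabla m_A=n\,\partial_nm_A+O(1)$, and
\[
(n(x)-n(y))\cdot n(y)=-\tfrac12|n(x)-n(y)|^2=O(\eps^2).
\]
Elsewhere $\nabla m_A=O(1)$. Hence $|L(n\cdot\nabla m_A)|\le C_1\eps$.

Choose $M_0\ge1$ and $c_0>0$ so that $L1=g'(m_A)-1\ge c_0$ outside the layer $\Sigma=\{|\varrho|\le M_0\eps\}$. Set
\[
\Psi=n\cdot\nabla m_A+2C_1\eps/c_0 .
\]
Then $L\Psi>0$ outside $\Sigma$, and $\Psi\ge c/\eps$ for $|\varrho|\le(M_0+1)\eps$. A non-positive minimum of $\Psi$ would lie outside $\Sigma$. At such a point $L\Psi=(g'(m_A)-1)\Psi+(\Psi-J_\eps*\Psi)\le0$, a contradiction. Thus
\begin{equation}\label{Psi}
0<\Psi\le C\Upsilon,\qquad|X_i\Psi|\le C\Upsilon,\qquad|L\Psi|\le C\eps .
\end{equation}
On $\Sigma$ we have $|L\Psi|\le C_2\eps^2\Psi$. So \eqref{gs} gives, for $e=\Psi v$,
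\begin{equation}\label{B}
\cB(e):=(Le,e)+C_2\eps^2\nrm e^2_{L^2(\Sigma)}\ge\frac12\iint J_\eps(x-y)\Psi(x)\Psi(y)|v(x)-v(y)|^2 .
\end{equation}
In particular $\cB$ is a non-negative quadratic form.

The weight $\Upsilon$ changes by a bounded factor over distances $\eps$. Along a normal, $\int\Upsilon\le C$ and $\int\Upsilon^2\le C/\eps$. Therefore \eqref{gs} and \eqref{Psi} also give
\begin{equation}\label{BZ}
\cB(\chi Z\Psi)\le C\eps\nrm Z^2_{H^1(\Gamma)}\qquad\text{for }Z\in H^1(\Gamma).
\end{equation}
We decompose any $e\in L^2(\T^d)$ as
\[
e=\chi Z\Psi+r,\qquad Z=\big(J_\eps*(e/\Psi)\big)\big|_\Gamma,
\]
and set
\[
\cN=\cN(e)=\nrm Z^2_{H^1(\Gamma)}+\eps^{-1}\nrm r^2 .
\]
By \eqref{BZ} and the trace theorem on the level sets of $\varrho$,
\begin{equation}\label{upper}
\eps^{-1}\cB(e)+\eps\nrm e^2+\nrm e_{L^1}^2+\nrm e_{-1}^2\le C\cN .
\end{equation}

\begin{prop}\label{prop-spec}
For all $e\in L^2(\T^d)$,
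\begin{gather}
\nrm Z^2\le C\big(\nrm e_{-1}\cN^{1/2}+\eps\cN\big),\label{Zint}\\
\cN\le C\eps^{-1}(Le,e)+C'\nrm e_{-1}^2,\label{spec}
\end{gather}
with positive constants $C,C'$ independent of $\eps$ and $t$.
\end{prop}

\begin{proof}
Let $v=e/\Psi$. For $x_0\in\Gamma$ let $B_{x_0}$ be the ball of radius $(M_0+1)\eps$ about $x_0$, and put
\[
I=\eps^{1-2d}\int_\Gamma\iint_{B_{x_0}\times B_{x_0}}|v(x)-v(y)|^2\,dx\,dy\,dx_0 .
\]
Divide the segment from $x$ to $y$ into a fixed large number of equal parts, and use $J(0)>0$. The inner double integral is then bounded by $C\eps^d\iint_{B_{x_0}\times B_{x_0}}J_\eps(x-y)|v(x)-v(y)|^2$. A given point lies in $B_{x_0}$ for a set of $x_0$ of measure $O(\eps^{d-1})$. Hence $I\le C\eps^2\cB(e)$ by \eqref{B}.

Since $\int\nabla J_\eps=0$, the Cauchy inequality gives $\eps^3\nrm{\nabla_\Gamma Z}^2\le CI$. If $x\in\Sigma$ has projection $\bar x$ on $\Gamma$, then
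\[
|v(x)-Z(\bar x)|^2\le C\eps^{-d}\int_{|y-\bar x|<\eps}|v(x)-v(y)|^2dy .
\]
Both $x$ and $y$ lie in $B_{x_0}$ whenever $|x_0-\bar x|<\eps$. So $\nrm{v-Z}^2_{L^2(\Sigma)}\le CI$. As $r=\Psi(v-Z)$ on $\Sigma$, we obtain
\[
\eps\nrm{\nabla_\Gamma Z}^2+\nrm r^2_{L^2(\Sigma)}\le C\cB(e).
\]

Next, $\cB(r)\ge\int(g'(m_A)-1)r^2\ge c_0\nrm r^2-C\nrm r_{L^2(\Sigma)}^2$, while $\cB(r)\le2\cB(e)+2\cB(\chi Z\Psi)$. With \eqref{BZ} this gives $\cN\le C\eps^{-1}\cB(e)+C\nrm Z^2$. Since $\eps\nrm e_{L^2(\Sigma)}^2\le C\nrm Z^2+2\eps^2\cN$, it follows that
\begin{equation}\label{spec0}
c\,\cN\le\eps^{-1}(Le,e)+C\nrm Z^2 .
\end{equation}
Finally,
\[
c\nrm Z^2\le(\chi Z\Psi,\chi Z)=(e-r,\chi Z)\le C\nrm e_{-1}\nrm Z_{H^1}+C\nrm r\nrm Z .
\]
This proves \eqref{Zint}. Together with \eqref{spec0} and Young's inequality, it proves \eqref{spec}.
\end{proof}

The mobility varies by order one across the layer. The next estimate controls the terms that this produces.

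\begin{prop}\label{prop-trace}
Let $e$ be smooth with zero mean, and let $-\nabla\cdot(\sigma_A\nabla w)=e$. Then
\[
\int\Upsilon|\nabla w|^2+\int|e||\nabla w|\le C\big(\nrm e_{-1}\cN^{1/2}+\eps\cN\big).
\]
\end{prop}

\begin{proof}
Note that $\nrm{\nabla w}\le C\nrm e_{-1}\le C\cN^{1/2}$. Let $X=X_i$. By \eqref{bounds}, $\nabla\cdot(\sigma_AX)$ is bounded. So for smooth $\phi$,
\[
(\sigma_A\nabla Xw,\nabla\phi)+(e,X\phi)=\int\sigma_AX(\nabla w\cdot\nabla\phi)+O(\nrm{\nabla w}\nrm{\nabla\phi})=O(\nrm{\nabla w}\nrm{\nabla\phi}).
\]
By \eqref{Psi} and the trace theorem,
\[
|(e,X\phi)|\le|(\nabla\cdot(\chi Z\Psi X),\phi)|+C\nrm r\nrm{\nabla\phi}\le C\cN^{1/2}\nrm\phi_{H^1}.
\]
The choice $\phi=Xw$ gives $\nrm{X_iw}_{H^1}\le C\cN^{1/2}$.

In the tube $|\varrho|\le r_0$, write $\nabla w=Y+n\,\partial_nw$ with $Y=(X_iw)_i$, and put $\mathsf F=\sigma_A\partial_nw$. The equation for $w$ becomes
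\[
\partial_n\mathsf F+Z\Psi=-r-\sigma_A\nabla\cdot Y-Y\cdot\nabla\sigma_A-\mathsf F\,\nabla\cdot n .
\]
Since $Y$ is tangential, $|Y\cdot\nabla\sigma_A|\le C|Y|$. So the right side has $L^2$ norm at most $C\cN^{1/2}$.

Let $\Theta=\sup_{|a|\le r_0}\int_{\varrho=a}|\nabla w|^2$. We apply the inequality
\[
\int_{\varrho=a}f^2\le C\int_{|\varrho|\le r_0}\big(f^2+|f\,\partial_nf|\big)
\]
to $\mathsf F$ and to the components of $Y$. This gives $\Theta\le C\nrm e_{-1}\cN^{1/2}+C\nrm Z\Theta^{1/2}$. The claim now follows from \eqref{Zint} and the bounds
\[
\int\Upsilon|\nabla w|^2\le C\big(\Theta+\nrm{\nabla w}^2\big),\qquad
\int|e||\nabla w|\le C\nrm Z\Big(\int\Upsilon|\nabla w|^2\Big)^{1/2}+\nrm r\nrm{\nabla w}.\qedhere
\]
\end{proof}

\subsection{Uniform stability in $H^{-1}$}

\begin{prop}\label{prop-stab}
Let $e$ be a smooth solution of $\partial_te=\cA e+\nabla\cdot G$ on $[t_0,T]$. Then
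\[
\sup_t\nrm e_{-1}^2+\int_{t_0}^T\cN(e)\,dt\le C\Big(\nrm{e(t_0)}_{-1}^2+\int_{t_0}^T\nrm G^2dt\Big).
\]
\end{prop}

\begin{proof}
The mean $\bar e$ is constant in time, and $|\bar e|\le\nrm{e(t_0)}_{-1}$. Put $\hat\Psi=\Psi/\int\Psi$ and $\tilde e=e-\bar e\,\hat\Psi$. We have $\int\Psi\ge c$, and $\cN(\hat\Psi)\le C$ by \eqref{Psi} and \eqref{spec}. So it suffices to estimate $\tilde e$.

Let $w$ have zero mean and solve $-\nabla\cdot(\sigma_A\nabla w)=\tilde e$. The energy $E=\int\sigma_A|\nabla w|^2$ is comparable to $\nrm{\tilde e}_{-1}^2$, and
\begin{align*}
\tfrac12E'={}&-\eps^{-1}(L\tilde e,\tilde e)-\big(\sigma'(m_A)\tilde e\,\nabla\mu_A+G,\nabla w\big)-\tfrac12\int\partial_t\sigma_A|\nabla w|^2\\
&+\bar e\,(\cA\hat\Psi-\partial_t\hat\Psi,w).
\end{align*}
By \eqref{Psi}, $|(\cA\Psi,w)|\le C\nrm{\tilde e}_{L^1}+C\int\Upsilon|\nabla w|$. Since $\partial_t\Psi=\partial_tn\cdot\nabla m_A+n\cdot\nabla\partial_tm_A$, an integration by parts gives
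\[
|(\partial_t\Psi,\phi)|\le C\int\Upsilon(|\phi|+|\nabla\phi|).
\]
We use this with $\phi=w$ and with $\phi=1$. By \eqref{upper}, the trace theorem and Proposition~\ref{prop-trace}, the last term of $\frac12E'$ is at most $C|\bar e|\,\cN(\tilde e)^{1/2}$.

Propositions~\ref{prop-spec} and~\ref{prop-trace} and Young's inequality now give
\[
E'+c\,\cN(\tilde e)\le C\big(E+\nrm G^2+\bar e^2\big).
\]
Gronwall's inequality completes the proof.
\end{proof}

\begin{cor}\label{cor-adj}
Let $\phi$ be a smooth solution of $\partial_t\phi+\cA^*\phi=-\psi$ on $[0,t_1]$. Then
\begin{align*}
\sup_t\nrm\phi_{H^1}&\le C\big(\nrm{\phi(t_1)}_{H^1}+\sup_t\nrm\psi_{H^1}\big),\\
\sup_t\nrm\phi_{C^4}&\preceq\nrm{\phi(t_1)}_{H^{d+4}}+\sup_t\nrm\psi_{H^{d+4}}.
\end{align*}
\end{cor}

\begin{proof}
The first bound is dual to Proposition~\ref{prop-stab} with $G=0$. Let $k=d+4$. By \eqref{Astar2}, $\nrm{\eps\cA^*\phi-\Delta\phi}_{H^{k-1}}\preceq\nrm\phi_{H^k}$. The energy estimate in $H^k$ thus reads
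\[
-\frac d{dt}\nrm\phi^2_{H^k}+\nrm\phi_{H^{k+1}}^2\le C\eps^{-l}\nrm\phi^2_{H^k}+\nrm\psi_{H^k}^2,\qquad l=l(d).
\]
Interpolate $H^k$ between $H^1$ and $H^{k+1}$, absorb the higher norm, and use the first bound. This costs only a power of $\eps$. Finally $H^k\subset C^4$.
\end{proof}

\section{Convergence proof for the Kawasaki dynamics}\label{sec-conv}

Let $(\phi_k)$ be the real trigonometric orthonormal basis of $H^{2d+5}(\T^d)$. Then $\sum_k\nrm{\phi_k}_{H^{d+4}}<\infty$. We measure the error in the weak norm
\[
\nrm\omega_*^2=\sum_k\lip\omega{\phi_k}^2 .
\]
It satisfies $\nrm\omega_*\le C$ and $\nu_t[\nrm\omega_*^2]\le CN^{-d}$. Put $\ell=3d+5$. For $\delta\le\eps$ and a smooth function $G$ on $(-1,1)$, duality gives the inverse inequality
\begin{equation}\label{inverse}
\big|J_\delta\star(G(m_A)\,\omega)\big|\le C\delta^{-\ell}\nrm\omega_* .
\end{equation}

\subsection{Preliminary estimates for the nonlinear terms}

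Fix $t$, and write $\nu=\nu_t$ and $m_x=m_A(x,t)$. Let $s^{xy}$ be $s$ with the spins at $x$ and $y$ exchanged. For $f\ge0$ put
\[
\cD_{xy}=\nu\Big[\big(\sqrt{f(s^{xy})}-\sqrt{f(s)}\,\big)^2\Big],\qquad\cI(f)=N^{2-d}\sum_b\cD_b .
\]

\begin{prop}\label{prop-static}
Let $N^{-1}\le\delta\le\eps$, and let $F$ be a remainder of size $A$. Then for every $f\ge0$,
\[
|\nu[fF]|\le CA\Big(\delta\,\cI(f)+\delta^{-2\ell-1}\,\nu\big[f\,(\nrm\omega_*^2+\varsigma)\big]\Big).
\]
\end{prop}

\begin{proof}
By homogeneity we may assume that $A=1$ and that $P=f\nu$ is a probability measure. Write $\nrm\cdot_P$ for the $L^2(P)$ norm.

\emph{Step 1: integration by parts.} Put $\hat\omega_x=\omega_x/(1-m_x^2)=1/(s_x+m_x)$, and
\begin{equation}\label{Y}
Y_{xy}=\hat\omega_y-\hat\omega_x+(m_y-m_x)\hat\omega_x\hat\omega_y=\hat\omega_x\hat\omega_y(s_x-s_y).
\end{equation}
Since $(1+s_xm_x)\hat\omega_x=s_x$, the product $\nu(s)Y_{xy}(s)$ is odd under $s\mapsto s^{xy}$. If $G$ depends neither on $s_x$ nor on $s_y$, it follows that $P[Y_{xy}G]=\frac12\nu[Y_{xy}G\,(f(s)-f(s^{xy}))]$. The ratio $\nu(s^{xy})/\nu(s)$ is bounded, so the Cauchy inequality gives
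\begin{equation}\label{ibp}
|P[Y_{xy}G]|\le C\cD_{xy}^{1/2}\nrm G_P .
\end{equation}
If $G$ does depend on $s_y$, we freeze that spin. Since $\cD_{xy}\le C$, this adds $C\osc_yG$ to the bound. Here $\osc_yG$ is the largest change of $G$ under a flip at $y$.

\emph{Step 2: averaging over $y$.} Let $\rho_{xy}=J_\delta(x-y)/\sum_{y'}J_\delta(x-y')$, so that $\rho_{xy}\le C(N\delta)^{-d}$. Define
\[
\xi_x^2=\sum_y\rho_{xy}\cD_{xy}+\delta^{-2\ell}P\big[\nrm\omega_*^2+\varsigma\big],\qquad\cJ=N^{-d}\sum_x\xi_x^2 .
\]
Note that $\xi_x\xi_y\ge(N\delta)^{-d}$ and $\cJ\ge\varsigma$. By \eqref{Y} and \eqref{inverse},
\[
\hat\omega_x=-\sum_y\rho_{xy}Y_{xy}+O(\delta^{-\ell}\nrm\omega_*).
\]
Hence, for $G$ not depending on $s_x$,
\begin{equation}\label{stein}
|P[\omega_xG]|\le C\xi_x\Big(\nrm G_P+\sum_y\xi_y\osc_yG\Big).
\end{equation}

For $|x-y|\le\delta$, the exchange of $x$ and $y$ is a product of $O(N\delta)$ exchanges along a lattice path, in which each bond is used at most twice. Each of these changes $\nu$ by a factor at most $\exp(C/(N\eps))$. As $\delta\le\eps$, the accumulated factor is bounded. So $\cD_{xy}\le CN\delta\sum_{b\in\text{path}}\cD_b$. Averaging over translations gives
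\begin{equation}\label{Jbound}
\cJ\le C\delta^2\cI+\delta^{-2\ell}P\big[\nrm\omega_*^2+\varsigma\big].
\end{equation}

\emph{Step 3: linear statistics.} For $W=\sum_ya_y\omega_y$ put $\tri W=(\sum a_y^2)^{1/2}+\sum|a_y|\xi_y$. Write $\nrm W_P^2=\sum_xa_xP[\omega_xW]$, and apply \eqref{stein} to $G=W-a_x\omega_x$. We get $\nrm W_P^2\le C\tri W(\nrm W_P+\tri W)$. Together with \eqref{stein}, this yields
\begin{equation}\label{lin}
\nrm W_P\le C\tri W,\qquad
|P[\omega_xW]|+|P[\omega_x\omega_{x'}W]|\le C\xi_x\tri W\quad\text{if }a_x=0 .
\end{equation}
If all $|a_y|\le CN^{-d}$, then $\tri W\le C\cJ^{1/2}$. So the second and third sums in \eqref{types} have expectation $O(\cJ)$. Their terms with $y=x$ contribute only $O(N^{-d})$.

\emph{Step 4: nearest neighbor products.} Consider the part of the first sum in \eqref{types} with a fixed direction $i$. We write it as $N^{-d}\sum_xG_x\omega_x\hat\omega_{x'}$ with $|G_x|\le1$.

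Let $Q$ be the lattice cube with lowest corner ${\bf e}_i/N$ and $\lfloor N/2\rfloor$ sites per side. It does not contain $0$. Join the corner to each site of $Q$ by a monotone lattice path that stays within $O(1/N)$ of the segment. Let $\mathsf f(b)$ be the fraction of these paths that use $b$. At lattice distance $k$ from the corner, $\mathsf f(b)\le C(1+k)^{1-d}$. Thus $\sum\mathsf f\le CN$ and $\sum\mathsf f^2\le C\log N$. By telescoping,
\[
\hat\omega_{x'}=|Q|^{-1}\sum_{y\in x+Q}\hat\omega_y-\sum_b\mathsf f(b-x)\nabla_b\hat\omega .
\]
The first term contributes $O(\cJ)$, by Step 3. The second contributes
\[
-N^{-d}\sum_bP[W_b\nabla_b\hat\omega],\qquad W_b=\sum_xG_x\,\mathsf f(b-x)\,\omega_x .
\]
The statistic $W_b$ does not depend on the spins of $b$. By Young's convolution inequality,
\[
N^{-d}\sum_b\tri{W_b}^2\le C(\log N+N^2\cJ)\le CN^2\cJ .
\]
For $b=(y,y')$, \eqref{Y}, \eqref{ibp} and \eqref{lin} give
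\[
|P[W_b\nabla_b\hat\omega]|\le C\big(\cD_b^{1/2}+(N\eps)^{-1}\xi_y\big)\tri{W_b}.
\]
Altogether $|P[F]|\le C(\cI\cJ)^{1/2}+C\eps^{-1}\cJ\le C(\delta\cI+\delta^{-1}\cJ)$. Now apply \eqref{Jbound}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-LLN}: convergence to the Mullins--Sekerka flow}

Our a-priori assumption is
\begin{equation}\label{apriori}
\nrm{\omega(t)}_*\le\theta ,
\end{equation}
where $\theta\in(0,1)$ is chosen below. We kill the process at rate $N^d$ whenever \eqref{apriori} fails, and call the killing time $\zeta$. Then
\begin{equation}\label{kill}
\int_0^T\mathbb P\big(\zeta>t,\ \nrm{\omega(t)}_*>\theta\big)\,dt=N^{-d}\,\mathbb P(\zeta\le T)\le N^{-d}.
\end{equation}
Put
\[
\cS=\int_0^T\mathbb E\big[1_{\zeta>t}\nrm{\omega(t)}_*^2\big]dt .
\]
Until $\theta$ is fixed, the constants and exponents in $\preceq$ do not depend on it.

\subsubsection{A preliminary estimate for time integrals}

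\begin{prop}\label{prop-BG}
Let $F_t$, $0\le t\le t_1\le T$, be remainders of size $A$ that are continuous in $t$. Put $R=\int_0^{t_1\wedge\zeta}F_t(s(t))\,dt$. Then for every $\vartheta>0$,
\[
\mathbb E\min(R^2,\vartheta^2)\preceq\vartheta A\,(\cS+\theta^{-2}\varsigma).
\]
\end{prop}

\begin{proof}
We attach to the process an angle that records the time integral. Let $du$ be normalized Lebesgue measure on $\mathbb R/2\pi\mathbb Z$. Let $u_0$ be independent of the process and of $\zeta$, with density $1+\frac12\cos u$. For $\lambda\in\mathbb R$ put
\[
u_t=u_0+\lambda\int_0^{t\wedge\zeta}F_{t'}(s(t'))\,dt' .
\]
On the event $\zeta>t$, the pair $(s(t),u_t)$ has a positive $C^1$ density $f_t(s,u)$ with respect to $\nu_t\otimes du$. We differentiate the entropy $\mathcal H=\int\nu_t[f\log f]\,du$. There are three mechanisms.
\begin{itemize}
\item The rotation of the angle contributes $-\lambda\,\nu_t[F_t\int\partial_u(f\log f)\,du]=0$.
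\item The killing contributes at most $N^d\nu_t(\nrm\omega_*>\theta)\le C\theta^{-2}$, because $-f(1+\log f)\le1$.
\item For the exchanges we use $a\log(a'/a)\le-(\sqrt{a'}-\sqrt a)^2+a'-a$, as in \cite{Ya}, and $c_b\ge\frac12$.
\end{itemize}
Including the time derivative of $\nu_t$, we obtain
\[
N^{-d}\mathcal H'\le\int\Big(-\cI(f_t(\cdot,u))+\nu_t[f_tF^0]\Big)du+C\theta^{-2}N^{-d}.
\]
By Proposition~\ref{prop-lattice}, $F^0$ is a remainder of size $\preceq1$. Apply Proposition~\ref{prop-static} for each $u$. We take for $\delta$ a power of $\eps$, depending only on $d$, for which at most half of $\cI$ is used. Since $\mathcal H(0)\le1$ and $\mathcal H\ge-1$,
\begin{equation}\label{fisher}
\int_0^{t_1}\!\!\int\cI(f_t(\cdot,u))\,du\,dt\preceq\cS+\theta^{-2}\varsigma,\qquad\text{uniformly in }\lambda .
\end{equation}

Now $\mathbb E\exp(iu_0)=\frac14$, and $u_0$ is independent of $R$. So
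\[
\tfrac14\big(\mathbb E\exp(i\lambda R)-1\big)=\mathbb E\exp(iu_{t_1})-\mathbb E\exp(iu_0)
=i\lambda\int_0^{t_1}\!\!\int\exp(iu)\,\nu_t[f_tF_t]\,du\,dt .
\]
Proposition~\ref{prop-static} and \eqref{fisher} give $\mathbb E(1-\cos\lambda R)\preceq|\lambda|A(\cS+\theta^{-2}\varsigma)$. To conclude, use the elementary bound $\min(R^2,\vartheta^2)\le C\vartheta^3\int_0^{1/\vartheta}(1-\cos\lambda R)\,d\lambda$.
\end{proof}

\subsubsection{The error estimate and the recovery of \eqref{apriori}}

For smooth $\phi$, Dynkin's formula and \eqref{dynkin} give
\begin{equation}\label{duhamel}
\lip{\omega(t_1)}{\phi(t_1)}=\lip{\omega(0)}{\phi(0)}+\int_0^{t_1}\Big(\lip\omega{\partial_t\phi+\cA^*\phi}+F^\phi\Big)dt+M^\phi_{t_1}.
\end{equation}
The martingale $M^\phi$ has predictable variation
\begin{equation}\label{QV}
\langle M^\phi\rangle_{t_1}=\frac{2}{\eps N^{d}}\int_0^{t_1}N^{-d}\sum_bc_b\,(1-s_xs_{x'})\,(N\nabla_b\phi)^2\,dt .
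\end{equation}

Fix $t_1$ and $k$. Let $\partial_t\phi+\cA^*\phi=0$ with $\phi(t_1)=\phi_k$, and put $A_k=\nrm{\phi_k}_{H^{d+4}}$. By Corollary~\ref{cor-adj}, $F^\phi$ has size $\preceq A_k$. The initial term and the martingale have second moments $\preceq A_k^2N^{-d}$. On the event $\zeta>t_1$, the integral of $F^\phi$ is the variable $R$ of Proposition~\ref{prop-BG}. We use
\[
\min((a+R)^2,\theta^2)\le2a^2+2\min(R^2,\theta^2),
\]
take $\vartheta=\theta$, and sum over $k$. The result is
\begin{equation}\label{key}
\mathbb E\big[1_{\zeta>t_1}\min(\nrm{\omega(t_1)}_*^2,\theta^2)\big]\preceq\theta\,\cS+\theta^{-1}\varsigma .
\end{equation}
Integrating in $t_1$ and using \eqref{kill}, we find $\cS\le C\eps^{-l}(\theta\cS+\theta^{-1}\varsigma)$ with $l=l(d)$.

We now fix $\theta=\eps^{l+\ell+2}$. The term $\theta\cS$ is absorbed. Hence
\begin{equation}\label{closed}
\cS\preceq\varsigma,\qquad\mathbb P\big(\zeta>t,\ \nrm{\omega(t)}_*>\theta/2\big)\preceq\varsigma\quad\text{for every }t\in[0,T],
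\end{equation}
where the second bound follows from \eqref{key}.

It remains to pass from one time to all times. Apply \eqref{duhamel} with the time-independent functions $\phi_k$. In the norm $\nrm\cdot_*$, $\omega$ is the sum of a process with Lipschitz constant $\preceq1$ and a martingale $M$. By \eqref{QV} and Doob's inequality, $\mathbb E\sup_t\nrm M_*^2\preceq N^{-d}$. Choose a grid in $[0,T]$, containing $0$ and having $\preceq1$ points, so that the Lipschitz part moves by at most $\theta/4$ in each step.

Suppose that \eqref{apriori} fails on $[0,T]$, and let $\zeta_0$ be the infimum of the failure times. Almost surely $\zeta>\zeta_0$, so the process is alive at the last grid point $t\le\zeta_0$. Either $\nrm{\omega(t)}_*>\theta/2$, or $\sup\nrm M_*\ge\theta/8$. By \eqref{closed},
\begin{equation}\label{recover}
\mathbb P(\zeta\le T)\le\mathbb P\Big(\sup_{t\le T}\nrm{\omega(t)}_*>\theta\Big)\preceq\varsigma .
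\end{equation}
For $a_d$ small and $K_d$ large, this probability is at most $C(N^{-1}+\eps^{K/2})$. The a-priori assumption is recovered.

When \eqref{apriori} holds, \eqref{inverse} gives $|h_t-J_\eps*m_A|\le C\eps^2$. By Lemma~\ref{lem-E}, $J_\eps*m_A\in\cE$, and its leading symbol tends to $\pm m_*$ as $z\to\pm\infty$. So $|J_\eps*m_A\mp m_*|\le C\eps\Upsilon$ for $\pm\varrho\ge0$. By step (a) with $k=0$, the next outer coefficient is $v^\pm/(g'(m_*)-1)$. Since $\Gamma^\eps$ is a smooth $O(\eps)$ perturbation of $\Gamma$, we have $v^\pm=\mu+O(\eps)$ away from $\Gamma$. This proves \eqref{LLN1} and \eqref{LLN2}. \qed

\begin{rem}
A Gronwall argument for the entropy would cost $\exp(C\eps^{-l})$. In \eqref{fisher}, scales below $\delta$ are controlled by the dissipation, and larger scales appear only through $\cS$. These larger scales are propagated by the linearized equation, and the nonlinear terms come back in \eqref{key} with the small factor $\theta$. The remaining powers of $1/\eps$ are paid for by the consistency order $K$ and by the constraint $\eps\ge N^{-a_d}$.
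\end{rem}

\subsection{Proof of Theorem~\ref{thm-CLT}: convergence of the fluctuations}

Fix $\psi$, and let $\varphi$ be as in \eqref{dual}. Let $\phi^\eps$ solve
\[
\partial_t\phi^\eps+\cA^*\phi^\eps=-\psi,\qquad\phi^\eps(T)=0 .
\]

\begin{prop}\label{prop-adj}
As $\eps\to0$, $\nabla\phi^\eps\to\nabla\varphi$ in $L^2(\T^d\times(0,T))$.
\end{prop}

\begin{proof}
We construct an approximate solution $\tilde\phi$ in the class $\cE$ of the interface $\Gamma^{\eps'}$, and set $\eps'=\eps$ at the end. Carry $\varphi$ to $\Gamma^{\eps'}$ by the graph map, extend it harmonically, and define $\Lambda$ as in \eqref{Mstar}. Displace $\Gamma^{\eps'}$ normally by $-\alpha\Lambda$, and apply Section~\ref{subsec-exp} with $\alpha$ as a further parameter. At $\alpha=0$ we have $\partial_\alpha\varrho=\Lambda$ near the interface, and
\[
L\,\partial_\alpha m_A=\eps\,\partial_\alpha\mu_A,\qquad(\eps\,\partial_\alpha m_A)\inn=\Lambda q' .
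\]
Away from the interface, $\partial_\alpha m_A=O(\eps)$.

Start with $\tilde\phi=[\varphi^\sharp]$, and put $S=\nabla\cdot(\sigma_A\nabla\tilde\phi)+\partial_\alpha m_A$. Then $S\in\eps^{-1}\cE$ and $S^\pm_{-1}=S_0^\pm=0$. Moreover
\[
\int(\eps S)\inn dz=\sigma_*\jump{\partial_n\varphi}+2m_*\Lambda=0 .
\]
So, as in step (b), a correction $\eps[v_1]$ to $\tilde\phi$ achieves $S\in\cE$, still with $S_0^\pm=0$. Repeat step (b) with $q'/(2m_*)$ in place of $\eta'$. A correction $\eps^2[v_2]$ then achieves $S\inn=\Lambda_1q'$, with $\Lambda_1$ smooth on the interface. By Lemma~\ref{lem-E}(ii),
\begin{equation}\label{Ssmall}
S=\eps\chi\Lambda_1\Psi+O(\eps).
\end{equation}
The construction is local in time and $\varphi$ vanishes near $T$. Hence $\tilde\phi(T)=0$. By \eqref{Astar1},
\[
\partial_t\tilde\phi+\cA^*\tilde\phi+\psi=\eps^{-1}LS+Q,\qquad
Q=\partial_t\tilde\phi-\partial_\alpha\mu_A-\sigma'(m_A)\nabla\mu_A\cdot\nabla\tilde\phi+\psi .
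\]
By Lemma~\ref{lem-E}(iii), $Q\in\cE$.

We compute $Q\inn$ at $\eps'=0$. Let $A=(\partial_n\tilde\phi)\inn$ and $B=(\partial_n\mu_A)\inn$. Their limits at $\pm\infty$ are $\partial_n\varphi^\pm$ and $\partial_n\mu^\pm$. By construction, and since $\lambda_0=0$,
\[
(\sigma(q)A)'=-\Lambda q',\qquad(\sigma(q)B)'=-Vq' .
\]
It follows that
\[
(\sigma(q)AB)'=-q'\big(VA+\Lambda B+\sigma'(q)AB\big).
\]
The fields $\partial_t+V\partial_n$ and $\partial_\alpha-\Lambda\partial_n$ annihilate $\varrho$ near the interface. So Lemma~\ref{lem-E}(i) gives
\[
Q\inn=\partial_t^\circ\varphi+\frac{\mathsf S\Lambda}{2m_*}+\psi-\big(VA+\Lambda B+\sigma'(q)AB\big)-\sigma'(q)\,\nabla_\Gamma\mu\cdot\nabla_\Gamma\varphi .
\]
Since $\int\sigma'(q)q'\,dz=0$, \eqref{Mstar} and \eqref{dual} yield
\[
\int Q\inn q'\,dz=-\cM^*\varphi+2m_*\psi=0 .
\]
At $\eps'=\eps$ this integral is therefore $O(\eps)$. Expanding $Q$ and $\eps\Psi$ along each normal, we conclude that $|(Q,\chi Z\Psi)|\le C\eps\nrm Z$.

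As $Q$ is bounded, it follows that $|(Q,e)|\le C\eps^{1/2}\cN(e)^{1/2}$ for every $e$. By \eqref{Ssmall} and \eqref{BZ}, $\cB(S)\le C\eps^2$. The Cauchy inequality for $\cB$, together with \eqref{upper}, gives
\[
\eps^{-1}|(LS,e)|\le\eps^{-1}\cB(S)^{1/2}\cB(e)^{1/2}+C\eps\nrm S\nrm e\le C\eps^{1/2}\cN(e)^{1/2}.
\]

Now let $G=\nabla(\phi^\eps-\tilde\phi)$, and solve $\partial_te=\cA e+\nabla\cdot G$ with $e(0)=0$. The product $(e,\phi^\eps-\tilde\phi)$ vanishes at $t=0$ and $t=T$. Integrating its time derivative and using Proposition~\ref{prop-stab}, we get
\[
\int_0^T\nrm G^2dt=-\int_0^T(\eps^{-1}LS+Q,e)\,dt\le C\eps^{1/2}\Big(\int_0^T\nrm G^2dt\Big)^{1/2}.
\]
So $G\to0$ in $L^2$. Finally, $\nabla\tilde\phi$ is bounded and converges to $\nabla\varphi$ off $\Gamma$.
\end{proof}

We can now finish the proof. By assumption $\varsigma\le2N^{-2}\log N$. With $\phi=\phi^\eps$, \eqref{duhamel} reads
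\[
\int_0^T\lip\omega\psi\,dt=\lip{\omega(0)}{\phi^\eps(0)}+\int_0^TF^{\phi}\,dt+M^{\phi}_T .
\]
Corollary~\ref{cor-adj} gives $\nrm{\phi^\eps}\le C$ and $\nrm{\phi^\eps}_{C^4}\preceq1$. We multiply by $(\eps N^d)^{1/2}$ and treat the three terms in turn, decreasing $a_d$ if necessary.

The first term is then centered with variance $O(\eps)$, so it vanishes in the limit.

For the second term, apply Proposition~\ref{prop-BG} with $\vartheta=N^{-7/4}$. With \eqref{closed} and \eqref{recover}, it gives
\begin{equation}\label{BGfinal}
\mathbb P\Big(\Big|\int_0^TF^\phi\,dt\Big|>N^{-7/4}\Big)\preceq N^{-1/4}\log N .
\end{equation}
This probability tends to zero. Also $(\eps N^d)^{1/2}N^{-7/4}\to0$, because $d\le3$.

For the third term, insert $c_b=1+O((N\eps)^{-1})$ and \eqref{split} in \eqref{QV}. The part linear in $\omega$ tends to zero in probability by \eqref{closed} and \eqref{recover}. The quadratic part is a remainder of size $\preceq1$, and it tends to zero as in \eqref{BGfinal}. By Proposition~\ref{prop-adj}, for every $t$,
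\[
\eps N^d\langle M^\phi\rangle_t=2\int_0^t\!\!\int(1-m_A^2)|\nabla\phi^\eps|^2+o(1)
\ \longrightarrow\ 2(1-m_*^2)\int_0^t\!\!\int|\nabla\varphi|^2
\]
in probability. The jumps of $(\eps N^d)^{1/2}M^\phi$ are $\preceq N^{-d/2-1}$, so they vanish uniformly. A sequence of martingales with uniformly vanishing jumps, whose predictable variations converge in probability to a continuous deterministic function, converges to the centered Gaussian martingale with that variance \cite[Ch.~7, Theorem~1.4]{EK}. Thus the third term converges to a centered Gaussian variable with variance \eqref{noise}.

By \eqref{dual}, this is the law of $-2m_*\int_0^T\!\int_{\Gamma_t}\gamma\psi$. Both sides of the asserted limit are linear in $\psi$, so joint convergence follows by the Cram\'er--Wold device. \qed

\end{document}
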